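\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\RR}{{\mathbb R}^2}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Trajectories of point vortices in the mean-field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

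\begin{document}

\begin{abstract}
We consider $N$ identical point vortices in the plane, with the exact Biot--Savart interaction and without noise, and we compare their trajectories with the flow of a smooth solution of the Euler equations.

We first show that if the initial vorticities are close in the infinite Wasserstein distance, then every vortex follows its Euler characteristic on any bounded time interval. No separation between the vortices is required. For independent initial positions, the largest error is at most $N^{-1/2+\eps}$. We then find the exact size of the error for a given vortex. It is $\sqrt{\ln N/N}$, which exceeds the rate $N^{-1/2}$ of smooth interactions, and the rescaled error converges to an explicit conditionally Gaussian process. The proofs use a corrected distance, measured in a moving frame, from whose time derivative the singular interactions disappear.
\end{abstract}

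\maketitle

\section{Introduction}

This article is concerned with the individual trajectories, for large $N$, of the point vortex system
\begin{equation}\label{eq:pv}
\dot z_j=\frac1N\sum_{k\neq j}K(z_j-z_k)\quad\text{for } j=1,\dots,N,\qquad K(x)=\frac1{2\pi}\frac{x^\perp}{|x|^2}.
\end{equation}
We take $N\geq2$ and distinct initial positions. As the circulations are positive, the solution is global and has no collision \cite[Chapter 4]{MP}. The empirical measure $\mu_t=N^{-1}\sum_j\delta_{z_j(t)}$ is meant to approximate a solution of the Euler equations
\begin{equation}\label{eq:euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,
\end{equation}
for which we assume throughout that
\begin{equation}\label{eq:data}
\omega_0\in C_c^\infty(\RR),\qquad \omega_0\geq0,\qquad \int_{\RR}\omega_0=1.
\end{equation}
The solution $\omega$ is then global, smooth and compactly supported in space, and all derivatives of $u$ are bounded on bounded time intervals \cite{MB}. We denote by $X(t,x)$ the flow of $u$.

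The convergence of $\mu_t$ is by now well understood. Schochet \cite{Schochet} showed that its limit points are weak solutions of \eqref{eq:euler}. Serfaty \cite{Serfaty} proved convergence with a rate by the modulated energy method, and Rosenzweig \cite{Rosenzweig} extended this to bounded vorticities. Other approaches to singular mean-field limits use the relative entropy \cite{JW}, or a multiscale mollification metric \cite{NS}.

Knowing $\mu_t$ at each time does not tell where a given vortex goes. For a Lipschitz kernel and independent data, $z_j(t)-X(t,z_j(0))$ is of order $N^{-1/2}$, and this is the classical form of propagation of chaos \cite{BH,Sznitman}. For the Biot--Savart kernel, close vortices have very large velocities, and they might rearrange themselves over long distances with no visible effect on $\mu_t$. The known results on trajectories avoid this difficulty in one of three ways. Goodman, Hou and Lowengrub \cite{GHL} start from a regular grid and show that the vortices remain well separated. Hauray \cite{Hauray} allows more general data, close to $\omega_0$ in the infinite Wasserstein distance $W_\infty$, but he needs a lower bound on the mutual distances and a kernel of size $|x|^{-s}$ with $s<1$. Fournier, Hauray and Mischler \cite{FHM} prove propagation of chaos in path space for the true kernel, but in the presence of Brownian noise. There are also H\"older bounds on the trajectories which hold for all initial positions \cite{DGC}, with constants depending on $N$.

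To our knowledge, it has remained open whether the solutions of \eqref{eq:pv} issued from independent positions follow the Euler flow, and at which rate. The goal of this paper is to answer both questions.

\subsection*{Main results}

Our first result is deterministic. It covers the endpoint $s=1$ left out in \cite{Hauray}, with no condition on the mutual distances or on the energy.

\begin{theorem}\label{thm:det}
Let $\omega_0$ satisfy \eqref{eq:data}, let $T>0$ and $0<\eps\leq1/20$. There exist $c,C>0$, depending only on $\omega_0$, $T$ and $\eps$, with the following property. If $\eta=W_\infty(\mu_0,\omega_0)$ satisfies $\eta^{1-\eps}\ln N\leq c$, then for all $t\in[0,T]$
\[
\max_{1\leq j\leq N}|z_j(t)-X(t,z_j(0))|+W_\infty(\mu_t,\omega_t)\leq C\eta^{1-\eps}\ln N .
\]
\end{theorem}

For random data we obtain the following bound, uniform over all the vortices.

\begin{theorem}\label{thm:all}
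Let $z_1(0),\dots,z_N(0)$ be independent with law $\omega_0$. For all $T>0$ and $\gamma<1/2$, there exists $c>0$ such that, for $N$ large enough,
\[
\mathbb P\Big(\max_{1\leq j\leq N}\,\sup_{0\leq t\leq T}|z_j(t)-X(t,z_j(0))|>N^{-\gamma}\Big)\leq e^{-N^c}.
\]
\end{theorem}

We next describe the error of a single vortex. We identify $\RR$ with $\mathbb C$. Given $x_0\in\RR$, we write the differential of the flow as
\begin{equation}\label{eq:F}
F_t\,\xi:=\nabla X(t,x_0)\,\xi=p_t\,\xi+q_t\,\bar\xi,\qquad |p_t|^2-|q_t|^2=1 .
\end{equation}
Let $(\zeta_k)_{k\geq0}$ be independent standard complex Gaussian variables, with $\E|\zeta_k|^2=1$. We set
\begin{equation}\label{eq:V}
V(t)=\sqrt{\frac{\omega_0(x_0)}{4\pi}}\;\sum_{k\geq0}\zeta_k\,\frac{\bar q_t^{\,k}}{\bar p_t^{\,k+1}},
\end{equation}
and we let $Y$ solve
\begin{equation}\label{eq:Y}
\dot Y=\nabla u\big(t,X(t,x_0)\big)\,Y+V(t),\qquad Y(0)=0 .
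\end{equation}

\begin{theorem}\label{thm:clt}
Under the assumptions of Theorem~\ref{thm:all}, the pair
\[
\Big(z_1(0),\ \sqrt{\frac N{\ln N}}\,\big(z_1(\cdot)-X(\cdot,z_1(0))\big)\Big)
\]
converges in law in $\RR\times C([0,T],\RR)$ to $(x_0,Y)$, where $x_0$ has law $\omega_0$ and is independent of $(\zeta_k)$.
\end{theorem}

\begin{remark*}
The exponent $1/2$ in Theorem~\ref{thm:all} is therefore optimal, and the rate $N^{-1/2}$ fails even for one vortex. At a fixed time and for independent positions, the velocity induced by $N$ point vortices is known to have Gaussian fluctuations with variance of order $\ln N/N$, see \cite{Jimenez,MML,CS}. Theorem~\ref{thm:clt} shows that these fluctuations govern the true dynamics, and it gives their time correlations:
\begin{equation}\label{eq:cov}
\E\big[V(t)\overline{V(s)}\,\big|\,x_0\big]=\frac{\omega_0(x_0)}{4\pi\,(\bar p_tp_s-\bar q_tq_s)},\qquad \E\big[V(t)V(s)\,\big|\,x_0\big]=0 .
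\end{equation}
Up to a prefactor and a conjugation, \eqref{eq:V} is the Gaussian power series of \cite{PV}, evaluated at the complex dilatation $q_t/p_t$ of the flow.
\end{remark*}

\begin{remark*}
Our proofs use both the smoothness of $\omega_0$ and the common sign of the circulations. We make no claim without these assumptions.
\end{remark*}

Section~\ref{sec:det} contains all the deterministic estimates and ends with the proof of Theorem~\ref{thm:det}. Theorems~\ref{thm:all} and~\ref{thm:clt} are proved in Sections~\ref{sec:all} and~\ref{sec:clt}. Two consequences are given in Section~\ref{sec:add}.

\medskip

Let us explain the two ingredients. The first one is a bound on $\mu_t-\omega_t$ at all scales, in a frame that moves with the vortex $z_1$. Near the origin of the frame this bound reaches the interparticle distance $N^{-1/2}$, and it deteriorates slowly away from it. We derive it from the symmetrized weak formulation used in \cite{Schochet}. Weights of this type are those of Bony's two-microlocal spaces \cite{Bony}, and a comparison across many scales is also the principle of \cite{NS}.

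The second ingredient deals with the scales on which nothing is known. Let $a_k$ be the squared distance from the $k$-th vortex to a moving reference point. Its derivative is unbounded. However, since $x\cdot K(x)=0$, the contributions of $z_m$ to $\dot a_k$ and of $z_k$ to $\dot a_m$ are opposite. We replace $(a_k)$ by
\begin{equation}\label{eq:H}
(H_1,\dots,H_N)=\operatorname*{argmin}_{H\in\R^N}\Big\{\frac12\sum_k(H_k-a_k)^2+\sigma\sum_{k<m}\max(H_k,H_m)\Big\},
\end{equation}
for a suitable $\sigma>0$. The indices split into blocks on which $H_k$ is constant, and $\dot H_k$ is the average of $\dot a_m$ over the block of $k$. The interactions inside a block thus cancel, while different blocks are automatically separated. The cancellation within a cluster is classical \cite{MP,DGC}, and the minimization \eqref{eq:H} is familiar from sticky particles \cite{BG} and convex clustering \cite{HJBV}. Combining them costs only the logarithm of the number of vortices involved.

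\medskip

\noindent\textbf{Notations.} We fix $T>0$ and $0<\eps\leq1/20$, and we set $h=N^{-1/2}$ and $K(0)=0$. We write $A\lesssim B$ when $A\leq CB$, where $C$ depends only on $\omega_0$, $T$ and $\eps$. Balls are closed. We choose $R_0$ such that $\supp\omega_t\subset B(0,R_0)$ on $[0,T]$, and we put $R_1=2R_0+3$.

We fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$, and we define
\[
K_{<r}=\chi(\cdot/r)K,\qquad K_{>r}=K-K_{<r},\qquad K_r=r\,\partial_rK_{<r}.
\]
These kernels are odd and orthogonal to $x$. The kernel $K_r$ is supported in $B(0,r)$ and $|\nabla^iK_r|\lesssim r^{-1-i}$. For a vector field $v$ we write $K\star v=K^1*v^1+K^2*v^2$. Finally, $\cT_m(\xi,\ell)$ is the set of functions $\varphi\in C^m(\RR)$ supported in $B(\xi,\ell)$ such that $|\nabla^i\varphi|\leq\ell^{-i}$ for $0\leq i\leq m$. Vector-valued test functions are treated componentwise.

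\section{Proof of Theorem~\ref{thm:det}}\label{sec:det}

\subsection{Some consequences of a discrepancy bound}\label{sub:static}

Time is frozen in this subsection. We consider a probability measure $\mu$ and a translate $\omega$ of one of the functions $\omega_t$, both supported in $B(0,R_1)$, and we set $\nu=\mu-\omega$. Given $\delta_0>0$, we introduce
\[
\delta(r)=\delta_0\Big(1+\frac r{\delta_0}\Big)^{\eps},\qquad \rho(\xi,\ell)=\delta(|\xi|+\ell)^{1+\eps}\,\ell^{-\eps},
\]
and we assume that $\delta(R_1+1)\leq1$. No constant below depends on $\delta_0$.

\begin{definition}\label{def:close}
We say that $\mu$ is \emph{$\delta_0$-close} to $\omega$ if
\[
|\la\nu,\varphi\ra|\leq\ell\,\rho(\xi,\ell)\qquad\text{whenever }\ \delta(|\xi|)\leq\ell\leq1\ \text{ and }\ \varphi\in\cT_5(\xi,\ell).
\]
\end{definition}

We call a pair $(\xi,\ell)$ \emph{admissible} if $|\xi|\leq\kappa$ and $\delta(|\xi|)/\kappa\leq\ell\leq\kappa$. Here $\kappa\geq1$ is a constant on which the estimates may depend. It will be enlarged finitely many times, and it always depends only on $\omega_0$, $T$ and $\eps$.

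The function $\delta$ is increasing and $\eps$-Lipschitz, and $\delta(\lambda r)\leq\lambda\delta(r)$ for $\lambda\geq1$. Hence, if $(\xi,\ell)$ is admissible and $d=\delta(|\xi|+\ell)$, we have
\begin{equation}\label{eq:w1}
\rho(\xi,\ell)\lesssim d\lesssim\ell,\qquad d^2\lesssim\ell\rho(\xi,\ell).
\end{equation}
Moreover, if $|\xi'-\xi|\lesssim\ell$ and $\min(d,\ell)\leq r\leq\ell$, then
\begin{equation}\label{eq:w2}
(\xi',r)\text{ is admissible}\qquad\text{and}\qquad\rho(\xi',r)\lesssim d^{1+\eps}r^{-\eps}.
\end{equation}
The definition of $\rho$ also gives
\begin{equation}\label{eq:w3}
\rho(\xi,r)\leq\Big(\frac r\ell\Big)^{\eps^2}\rho(\xi,\ell)\quad\text{for }r\geq\ell,\qquad
\rho(\xi,\ell)\geq\delta_0\Big(1+\frac{|\xi|+\ell}{\delta_0}\Big)^{\eps^2}.
\end{equation}
In particular $\rho(0,1)\lesssim\rho(\xi,\ell)/\ell$ for admissible pairs. Note finally that $\rho(0,r)$ is comparable to $\delta_0(r/\delta_0)^{\eps^2}$ when $r\gtrsim\delta_0$.

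In the next three lemmas we assume that $\mu$ is $\delta_0$-close to $\omega$.

\begin{lemma}\label{lem:test}
We have $\mu(B(\xi,\ell))\lesssim\ell^2$ whenever $\ell\gtrsim\delta(|\xi|)$. If $(\xi,\ell)$ is admissible and $\varphi\in\cT_2(\xi,\ell)$, then
\begin{equation}\label{eq:test}
|\la\nu,\varphi\ra|\lesssim\ell\rho(\xi,\ell).
\end{equation}
\end{lemma}

\begin{proof}
For the first claim we may assume that $\delta(|\xi|)\leq\ell\leq1/2$. We test $\nu$ against a nonnegative function of $C\cT_5(\xi,2\ell)$ equal to $1$ on $B(\xi,\ell)$. The claim follows from \eqref{eq:w1}, because $\mu\geq0$ and $\omega$ is bounded.

We now prove \eqref{eq:test} for $\varphi\in\cT_5(\xi,\ell)$. If $\ell\leq\delta(|\xi|)$, then $\rho(\xi,\ell)\geq\ell$ and the first claim suffices. If $\ell>1$, we split $\varphi$ into a bounded number of functions of $C\cT_5(\xi',1)$, among which only those with $|\xi'|\leq R_1+1$ contribute. These functions, and the remaining values of $\ell$, are covered by Definition~\ref{def:close}.

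Let finally $\varphi\in\cT_2(\xi,\ell)$. We put $d=\delta(|\xi|+\ell)$ and $r_0=\min(d,\ell)$, and we take an even mollifier $\vartheta_r$ supported in $B(0,r)$. Then
\[
\varphi=\varphi*\vartheta_\ell+(\varphi-\varphi*\vartheta_{r_0})+\int_{r_0}^\ell\varphi_r\,\frac{dr}r,\qquad\varphi_r=-r\,\partial_r(\varphi*\vartheta_r).
\]
The first term belongs to $C\cT_5(\xi,2\ell)$. The second one is bounded by $Cr_0^2/\ell^2$ and supported in $B(\xi,2\ell)$, so it contributes at most $Cd^2$. Since the moments of order $0$ and $1$ of $\partial_r\vartheta_r$ vanish, we have $|\nabla^i\varphi_r|\lesssim(r/\ell)^2r^{-i}$ for $i\leq5$. A partition of unity splits $\varphi_r$ into $O(\ell^2/r^2)$ functions of $C(r/\ell)^2\cT_5(\xi',r)$. By \eqref{eq:w2} and the previous case, $|\la\nu,\varphi_r\ra|\lesssim d^{1+\eps}r^{1-\eps}$. Integrating in $r$ and using \eqref{eq:w1}, we obtain \eqref{eq:test}.
\end{proof}

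We turn to the velocity. We set
\[
w=K*\nu,\qquad w_r=K_r*\nu,\qquad w_{>r}=K_{>r}*\nu,\qquad v=w_{>\delta_0}(0).
\]

\begin{lemma}\label{lem:vel}
We have $|v|\lesssim\rho(0,1)$. If $(\xi,\ell)$ is admissible, then
\[
|w_{>\ell}(\xi)-v|+\ell\,|\nabla w_{>\ell}(\xi)|+\ell^2|\nabla^2w_{>\ell}(\xi)|\lesssim\rho(\xi,\ell).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:test} gives $|\nabla^iw_r(\xi)|\lesssim\rho(\xi,r)r^{-i}$ for admissible $(\xi,r)$ and $i\leq2$. Let $L=2\kappa$. After multiplying $K_{>L}(\xi-\cdot)$ by a fixed cutoff equal to $1$ on $B(0,R_1)$, the same lemma gives $|\nabla^iw_{>L}|\lesssim\rho(0,1)$. The bounds on $v$ and on the derivatives now follow from \eqref{eq:w3}, from the size of $\rho(0,r)$, and from
\[
w_{>\ell}=\int_\ell^Lw_r\,\frac{dr}r+w_{>L}.
\]
For the remaining bound, we set $R=|\xi|+\ell$ and write
\[
w_{>\ell}(\xi)-v=\big(w_{>R}(\xi)-w_{>R}(0)\big)+\int_\ell^Rw_r(\xi)\,\frac{dr}r-\int_{\delta_0}^Rw_r(0)\,\frac{dr}r .
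\]
The first and third terms are $O(\rho(0,R))$, and $\rho(0,R)\leq\rho(\xi,\ell)$. In the second term we have $\rho(\xi,r)\lesssim\delta(R)^{1+\eps}r^{-\eps}$, so the integral is $O(\rho(\xi,\ell))$.
\end{proof}

The equation for $\nu$ will involve the quadratic term
\[
Q(\varphi)=\frac12\iint K(x-x')\cdot\big(\nabla\varphi(x)-\nabla\varphi(x')\big)\,d\nu(x)\,d\nu(x'),
\]
whose integrand is bounded by $\|\nabla^2\varphi\|_{L^\infty}$.

\begin{lemma}\label{lem:flux}
If $(\xi,\ell)$ is admissible and $\varphi\in\cT_5(\xi,\ell)$, then
\begin{align}
|Q(\varphi)-\la\nu,v\cdot\nabla\varphi\ra|&\lesssim\delta(|\xi|+\ell)^2,\label{eq:quad}\\
\Big|\int\varphi\;w\cdot\nabla\omega\Big|&\lesssim\ell^2\big(\rho(\xi,\ell)+\rho(0,1)\big).\label{eq:lin}
\end{align}
Both right-hand sides are $O(\ell\rho(\xi,\ell))$. Moreover, $|Q(g)|\lesssim\delta(1)^2\|g\|_{C^5}$ for all $g\in C^5_b(\RR)$.
\end{lemma}

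\begin{proof}
Let $d=\delta(|\xi|+\ell)$ and $r_0=\min(d,\ell)$. We split $Q$ according to
\[
K=K_{>\ell}+K_{<r_0}+\int_{r_0}^\ell K_r\,\frac{dr}r .
\]
The part coming from $K_{>\ell}$ equals $\la\nu,w_{>\ell}\cdot\nabla\varphi\ra$. By Lemma~\ref{lem:vel}, the function $(w_{>\ell}-v)\cdot\nabla\varphi$ belongs to $C\ell^{-1}\rho(\xi,\ell)\cT_2(\xi,\ell)$. Its integral against $\nu$ is therefore $O(\rho(\xi,\ell)^2)=O(d^2)$.

For $K_{<r_0}$, the integrand is $O(\ell^{-2})$ and vanishes unless $|x-\xi|\leq2\ell$ and $|x-x'|\leq r_0$. By the mass bound of Lemma~\ref{lem:test}, this part is $O(\ell^{-2}\ell^2r_0^2)=O(d^2)$.

For $r_0\leq r\leq\ell$, let $J(x,x')=K_r(x-x')\cdot(\nabla\varphi(x)-\nabla\varphi(x'))$. Its derivatives of order $i\leq4$ are $O(\ell^{-2}r^{-i})$. Put $\rho_r=d^{1+\eps}r^{-\eps}$. By \eqref{eq:w2} and \eqref{eq:test}, the function $G(x)=\la\nu,J(x,\cdot)\ra$ satisfies
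\[
|\nabla^iG|\lesssim\ell^{-2}\,r^{1-i}\rho_r\quad\text{for }i\leq2,\qquad\supp G\subset B(\xi,2\ell).
\]
We split $G$ into $O(\ell^2/r^2)$ pieces of radius $r$ and apply \eqref{eq:test} again, which gives $|\la\nu,G\ra|\lesssim\rho_r^2$. As $r_0\gtrsim d$, we have $\int_{r_0}^\ell\rho_r^2\,dr/r\lesssim d^2$, and \eqref{eq:quad} follows.

For \eqref{eq:lin} we write $w=w_{>\ell}+K_{<\ell}*\nu$. On $B(\xi,\ell)$ we have $|w_{>\ell}|\lesssim\rho(\xi,\ell)+\rho(0,1)$ by Lemma~\ref{lem:vel}. The other part contributes $-\la\nu,K_{<\ell}\star(\varphi\nabla\omega)\ra$, where the test function lies in $C\ell\,\cT_2(\xi,2\ell)$. This proves \eqref{eq:lin}.

The comparison with $\ell\rho(\xi,\ell)$ follows from \eqref{eq:w1} and from $\rho(0,1)\lesssim\rho(\xi,\ell)/\ell$. For the last claim, we multiply $g$ by a cutoff equal to $1$ near $B(0,R_1)$, which does not change $Q(g)$. We then apply \eqref{eq:quad}, together with $|v|\,|\la\nu,\nabla g\ra|\lesssim\rho(0,1)^2\|g\|_{C^5}$.
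\end{proof}

\subsection{Propagation of the bound in a moving frame}\label{sub:prop}

We go back to \eqref{eq:pv} and \eqref{eq:euler}, and we set $\nu_t=\mu_t-\omega_t$. Let $\delta_*\geq h$, and let $\Lambda\geq1$ be a constant to be chosen. We put
\[
\delta_0(t)=\delta_*e^{\Lambda t},
\]
and we denote by $\delta_t$ and $\rho_t$ the corresponding weights. As $\delta(r)=\delta_0^{1-\eps}(\delta_0+r)^\eps$, we have
\begin{equation}\label{eq:growth}
\delta_s\leq\delta_t,\qquad\rho_s\leq e^{-\Lambda(t-s)/2}\rho_t\qquad\text{for }s\leq t .
\end{equation}
The origin of the frame is the solution of
\begin{equation}\label{eq:y}
\dot y=u(t,y)+v(t),\qquad v(t)=(K_{>\delta_0(t)}*\nu_t)(y),\qquad y(0)=z_1(0).
\end{equation}
This ordinary differential equation has a bounded right-hand side, smooth in $y$. We set $\xi_j=z_j-y$, and we denote by $\tilde\mu_t,\tilde\omega_t,\tilde\nu_t$ the translates of $\mu_t,\omega_t,\nu_t$ by $-y(t)$. Then $v(t)$ is the vector $v$ of Subsection~\ref{sub:static} for $\tilde\nu_t$.

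Let $\Xi_{s,t}$ be the flow, from time $s$ to time $t$, of the field
\[
\tilde u(t,\xi)=u(t,y(t)+\xi)-u(t,y(t)).
\]
It fixes the origin. Its derivatives of order at least one are bounded in terms of $\omega_0$ and $T$ only, whatever the curve $y$.

Since $K$ is odd, both $m=\mu$ and $m=\omega$ satisfy
\[
\frac d{dt}\la m_t,g\ra=\frac12\iint K(x-x')\cdot\big(\nabla g(x)-\nabla g(x')\big)\,dm_t(x)\,dm_t(x').
\]
We subtract these identities and use that $K*\nu_t$ is divergence free. For time-dependent test functions this yields
\begin{equation}\label{eq:weak}
\frac d{dt}\la\nu_t,g\ra=\la\nu_t,\partial_tg+u\cdot\nabla g\ra-\int g\,(K*\nu_t)\cdot\nabla\omega_t+Q(g).
\end{equation}
In particular, if $\varphi_s=\varphi\circ\Xi_{s,t}$, then
\begin{equation}\label{eq:weak2}
\frac d{ds}\la\tilde\nu_s,\varphi_s\ra=Q(\varphi_s)-\la\tilde\nu_s,v(s)\cdot\nabla\varphi_s\ra-\int\varphi_s\,w\cdot\nabla\tilde\omega_s,
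\end{equation}
where $Q$ and $w$ are now built from $\tilde\nu_s$.

Until the end of Subsection~\ref{sub:traj} we make the following assumptions, in which the constants $c_0,c_1\in(0,1)$ remain to be chosen:
\begin{equation}\label{eq:hyp}
\begin{cases}
|\la\tilde\nu_0,\varphi\ra|\leq c_0\,\ell\rho_0(\xi,\ell)\quad\text{for all }\xi\in\RR,\ \ell\geq\delta_*,\ \varphi\in\cT_2(\xi,\ell),\\[2pt]
\max_j\dist(z_j(0),\supp\omega_0)\leq\delta_*,\qquad\delta_*\geq h,\qquad\delta_*^{1-\eps}\ln N\leq c_1 .
\end{cases}
\end{equation}
We shall fix $\Lambda$ and $c_0$ first. The constant $c_1$ is chosen afterwards, and in particular it is so small that $\delta_T(R_1+1)\leq1$ and $\delta_*\leq1/2$.

Let $T_*\in(0,T]$ be the largest time such that $y$ and all the $z_j$ stay in $B(0,R_0+1)$ on $[0,T_*]$. On this interval, $\tilde\mu_t$ and $\tilde\omega_t$ are supported in $B(0,R_1)$.

\begin{proposition}\label{prop:close}
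There exist $\Lambda$ and $c_0$, depending only on $\omega_0$, $T$ and $\eps$, such that $\tilde\mu_t$ is $\delta_0(t)$-close to $\tilde\omega_t$ for all $t\in[0,T_*]$.
\end{proposition}

\begin{proof}
The property holds at time $0$ by \eqref{eq:hyp}. Assume that it holds on $[0,t]$. Let $\delta_t(|\xi|)\leq\ell\leq1$ and $\varphi\in\cT_5(\xi,\ell)$. We may suppose that $|\xi|\leq R_1+1$, as otherwise $\la\tilde\nu_t,\varphi\ra=0$.

For $s\leq t$, the function $\varphi_s$ belongs to $C\cT_5(\Xi_{t,s}\xi,C\ell)$, and $|\Xi_{t,s}\xi|\lesssim|\xi|$. The pair $(\Xi_{t,s}\xi,C\ell)$ is thus admissible at time $s$, and its weight is $O(\rho_s(\xi,\ell))$. We integrate \eqref{eq:weak2} and use \eqref{eq:hyp}, Lemma~\ref{lem:flux} and \eqref{eq:growth}:
\[
|\la\tilde\nu_t,\varphi\ra|\leq Cc_0\,\ell\rho_0(\xi,\ell)+C\int_0^t\ell\rho_s(\xi,\ell)\,ds\leq C\Big(c_0+\frac2\Lambda\Big)\ell\rho_t(\xi,\ell).
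\]
The constant $C$ does not depend on $\Lambda$ or $c_0$. We choose these so that $C(c_0+2/\Lambda)\leq1/2$.

It remains to run a continuity argument. The set of pairs $(\xi,\ell)$ in Definition~\ref{def:close} decreases with time, and $\rho_t$ is continuous and increasing in $t$. Hence the property passes to the limit along increasing sequences of times. For these pairs we also have $\ell\rho_t\geq\delta_*^2$ and $|\nabla\varphi|\leq1/\delta_*$. For the given solution of \eqref{eq:pv}, the maps $t\mapsto\la\tilde\nu_t,\varphi\ra$ are therefore equi-Lipschitz, and the bound with the factor $1/2$ at a time $t<T_*$ implies the property slightly beyond $t$. It thus holds on $[0,T_*]$.
\end{proof}

From now on $\Lambda$ and $c_0$ are fixed. On $[0,T_*]$ we have, by Lemma~\ref{lem:vel},
\begin{equation}\label{eq:sizes}
\delta_T(R_1+1)+\rho_T(0,1)+|v(t)|\lesssim\delta_*^{1-\eps}.
\end{equation}

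\subsection{Vortex trajectories}\label{sub:traj}

Proposition~\ref{prop:close} says nothing about distances smaller than $\delta_t$, and it gives no bound on the velocity of a vortex. We now control the displacements. We begin with the properties of \eqref{eq:H}.

\begin{lemma}\label{lem:blocks}
Let $\sigma>0$. The map $a\mapsto H$ defined by \eqref{eq:H} is Lipschitz on $\R^N$, and $H_k\leq a_k$ for all $k$. Given $j$, let $B_-$, $B$ and $B_+$ be the sets of indices $k$ such that $H_k<H_j$, $H_k=H_j$ and $H_k>H_j$, and let $n_-=|B_-|$, $n=|B|$. Then:
\begin{enumerate}
\item[(i)] $a_k\leq H_j+\sigma(n_-+n)$ for all $k\in B_-\cup B$;
\item[(ii)] $\frac1n\sum_{k\in B}a_k=H_j+\sigma\big(n_-+\frac{n-1}2\big)$;
\item[(iii)] for all $k\in B$ and every set $I$ of indices disjoint from $B$,
\[
\sum_{m\in I}\frac1{|a_k-a_m|}\leq\frac4\sigma\sum_{i=1}^{|I|}\frac1i .
\]
\end{enumerate}
\end{lemma}

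\begin{proof}
The map $a\mapsto H$ is the proximal map of a convex function, so it is well defined and $1$-Lipschitz. The optimality condition reads
\[
a_k=H_k+\sigma\sum_{m\neq k}\theta_{km},
\]
where $\theta_{km}\in[0,1]$, $\theta_{km}+\theta_{mk}=1$, and $\theta_{km}=1$ if $H_k>H_m$. This gives $H_k\leq a_k$, (i) and (ii), as well as
\[
H_j+\sigma n_-\leq a_k\leq H_j+\sigma(n_-+n-1)\qquad\text{for }k\in B .
\]
If $S$ is a set of $i$ indices, the sum of $\theta_{km}$ over distinct $k,m\in S$ equals $i(i-1)/2$. Therefore
\begin{align*}
\frac1i\sum_{m\in S}a_m&\geq H_j+\sigma(n_-+n)+\sigma\,\frac{i-1}2&&\text{if }S\subset B_+,\\
\frac1i\sum_{m\in S}a_m&\leq H_j+\sigma(n_--i)+\sigma\,\frac{i-1}2&&\text{if }S\subset B_- .
\end{align*}
Let $k\in B$. In both cases $S$ contains an index $m$ with $|a_m-a_k|\geq\sigma i/2$. So, in each of the sets $B_\pm$, the $i$-th closest value to $a_k$ is at distance at least $\sigma i/2$. This proves (iii).
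\end{proof}

\begin{proposition}\label{prop:trap}
There exists $c>0$, depending only on $\omega_0$, $T$ and $\eps$, such that the following holds. If $0\leq s\leq t\leq T_*$ and
\[
\delta_T(|\xi_j(s)|)\leq\ell\leq1,\qquad t-s\leq\frac c{\ln(2+N\ell^2)},
\]
then $|\xi_j(t)-\Xi_{s,t}\,\xi_j(s)|\leq2\ell$.
\end{proposition}

\begin{proof}
For $t\in[s,T_*]$ we set
\[
b(t)=\Xi_{s,t}\,\xi_j(s),\qquad a_k(t)=\frac{|\xi_k(t)-b(t)|^2}{\ell^2},\qquad n_0=N\ell^2\geq1 .
\]
Since $|b(t)|\lesssim|\xi_j(s)|$, we have $\delta_t(|b(t)|)\lesssim\ell$. By Proposition~\ref{prop:close} and Lemma~\ref{lem:test}, there is a constant $C_1$ such that
\begin{equation}\label{eq:count}
\#\{k:\ a_k(t)\leq A\}\leq C_1n_0A\qquad\text{for all }A\geq1 .
\end{equation}
We define $H(t)$ by \eqref{eq:H} with $\sigma=1/(2C_1n_0)$. The function $H_j$ is Lipschitz in time, and $H_j(s)\leq a_j(s)=0$.

The pair $(B,n_-)$ of Lemma~\ref{lem:blocks} takes finitely many values. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence (ii) yields
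\begin{equation}\label{eq:Hdot}
\dot H_j=\frac1n\sum_{k\in B}\dot a_k\qquad\text{for a.e. }t .
\end{equation}

Consider a time at which $H_j\leq1$. By (i) and \eqref{eq:count},
\[
n_-+n\leq C_1n_0\big(1+\sigma(n_-+n)\big),
\]
so that $\sigma(n_-+n)\leq1$. It follows that
\begin{equation}\label{eq:a2}
a_k\leq2\qquad\text{for all }k\in B .
\end{equation}
In particular $(\xi_k,\ell)$ is admissible for $k\in B$. From \eqref{eq:pv} and \eqref{eq:y} we get
\[
\dot\xi_k=\tilde u(t,\xi_k)+\big(w_{>\ell}(\xi_k)-v\big)-(K_{<\ell}*\tilde\omega_t)(\xi_k)+\frac1N\sum_{m\neq k}K_{<\ell}(\xi_k-\xi_m).
\]
The second term is $O(\ell)$ by Lemma~\ref{lem:vel} and \eqref{eq:w1}. The third term and $\tilde u(t,\xi_k)-\dot b$ are also $O(\ell)$. Therefore, for $k\in B$,
\[
\dot a_k=O(1)+\frac2{n_0}\sum_{m\neq k}\Gamma_{km},\qquad\Gamma_{km}=(\xi_k-b)\cdot K_{<\ell}(\xi_k-\xi_m).
\]
The kernel $K_{<\ell}$ is odd and orthogonal to its argument, so $\Gamma_{km}=-\Gamma_{mk}$. The terms with $m\in B$ thus cancel in \eqref{eq:Hdot}.

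If $k\in B$ and $\Gamma_{km}\neq0$, then $|\xi_k-\xi_m|\leq\ell$. By \eqref{eq:a2}, we have $a_m\leq6$ and $|a_k-a_m|\leq4|\xi_k-\xi_m|/\ell$, so that $|\Gamma_{km}|\lesssim1/|a_k-a_m|$. By \eqref{eq:count} there are at most $6C_1n_0$ such indices $m$. We deduce from (iii) that
\[
\dot H_j\lesssim1+\frac{\ln(2+n_0)}{n_0\,\sigma}\lesssim\ln(2+n_0)\qquad\text{a.e. on }\{H_j\leq1\}.
\]
Consequently $H_j\leq1$ as long as $t-s\leq c/\ln(2+n_0)$. We conclude by \eqref{eq:a2} with $k=j$.
\end{proof}

\begin{corollary}\label{cor:traj}
If $c_1$ is small enough, then $T_*=T$, and on $[0,T]$ we have
\begin{equation}\label{eq:traj}
|y(t)-X(t,z_1(0))|\lesssim\delta_*^{1-\eps},\qquad\max_j|z_j(t)-X(t,z_j(0))|\lesssim\delta_*^{1-\eps}\ln N .
\end{equation}
If moreover $\delta_*=Mh$, then $|z_1(t)-y(t)|\leq C_Mh$, where $C_M$ depends only on $M$, $\omega_0$, $T$ and $\eps$.
\end{corollary}

\begin{proof}
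Let $S_j=\sup_{[0,T_*]}|\xi_j|$ and $\ell_j=\delta_T(S_j)$. We cut $[0,t]$ into $O(\ln(2+N\ell_j^2))$ intervals on which Proposition~\ref{prop:trap} applies with $\ell=\ell_j$. The maps $\Xi_{s,t}$ are uniformly Lipschitz, so a telescopic sum gives
\begin{equation}\label{eq:tele}
|\xi_j(t)-\Xi_{0,t}\,\xi_j(0)|\lesssim\ell_j\ln(2+N\ell_j^2)\qquad\text{on }[0,T_*].
\end{equation}
By \eqref{eq:sizes}, the right-hand side is $O(\delta_*^{1-\eps}\ln N)$.

For any $\xi$, the curve $x(t)=y(t)+\Xi_{0,t}\,\xi$ solves $\dot x=u(t,x)+v(t)$. By \eqref{eq:sizes} and Gronwall's lemma, it stays within $C\delta_*^{1-\eps}$ of $X(t,x(0))$. Taking $\xi=0$ and $\xi=\xi_j(0)$, we get \eqref{eq:traj} on $[0,T_*]$. The points $X(t,z_j(0))$ are within $C\delta_*$ of $\supp\omega_t$. For $c_1$ small, $y$ and the $z_j$ therefore stay in $B(0,R_0+1/2)$, which forces $T_*=T$.

Finally $\xi_1(0)=0$, so \eqref{eq:tele} gives $S_1\lesssim\ell_1\ln(2+N\ell_1^2)$. When $\delta_*=Mh$, the number $A=S_1/h$ thus satisfies $A\leq C_M(1+A)^\eps\ln(2+A)$. It is bounded because $\eps<1$.
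\end{proof}

\subsection{Proof of Theorem~\ref{thm:det} completed}

Let $\pi$ be a coupling of $\mu_0$ and $\omega_0$ supported in $\{|x-x'|\leq\eta\}$. Each $z_j(0)$ is within $\eta$ of $\supp\omega_0$. Moreover $\omega_0(B(z_1(0),\eta))\geq1/N$, so that $\eta\gtrsim h$. For $\ell\geq\eta$ and $\varphi\in\cT_2(\xi,\ell)$, with any center $\xi$, we have
\[
|\la\nu_0,\varphi\ra|\leq\int|\varphi(x)-\varphi(x')|\,d\pi\leq\frac\eta\ell\,\omega_0\big(B(\xi,2\ell)\big)\lesssim\eta\,\ell .
\]
As $\rho_0\geq\delta_*$ by \eqref{eq:w3}, the assumptions \eqref{eq:hyp} hold when $\delta_*$ is a large constant multiple of $\eta$ and $c$ is small. The bound on the trajectories is then \eqref{eq:traj}. The bound on $W_\infty(\mu_t,\omega_t)$ follows, because $X(t,\cdot)$ is Lipschitz and transports $\omega_0$ to $\omega_t$. \qed

\section{Proof of Theorem~\ref{thm:all}}\label{sec:all}

The initial positions are now independent with law $\omega_0$, and we write $x_0=z_1(0)$. We only need to check the first line of \eqref{eq:hyp}. Recall that $\tilde\nu_0$ is the translate of $\nu_0$ by $-x_0$.

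\begin{lemma}\label{lem:init}
For $M\geq1$, there is an event $\Omega_M$ of probability at least $1-Ce^{-\sqrt M}$ on which
\[
|\la\tilde\nu_0,\varphi\ra|\lesssim\sqrt M\,h\ell\,\Big(1+\frac{|\xi|+\ell}h\Big)^{\eps^2}\qquad\text{for all }\xi\in\RR,\ \ell\geq h,\ \varphi\in\cT_2(\xi,\ell).
\]
\end{lemma}

\begin{proof}
We condition on $x_0$. For $k\geq0$ and $m\in\mathbb Z^2$, let $S=S_{k,m}$ be the square with lower left corner $2^khm$ and side $L=2^{k+2}h$. For $x\in S$, let $S[x]$ be the rectangle with the same lower left corner and with upper right corner $x$. We set
\[
D_S=\frac1{L^2}\int_S|\tilde\nu_0(S[x])|\,dx .
\]
The variable $\tilde\nu_0(S[x])/(hL)$ is the sum of $N-1$ independent centered terms and of one deterministic term, all bounded by $h/L\leq1$. The sum of their variances is at most $N(h/L)^2\|\omega_0\|_{L^\infty}L^2=\|\omega_0\|_{L^\infty}$. Using $e^t\leq1+t+t^2$ for $|t|\leq1$, and then Jensen's inequality, we find $\E\exp(D_S/(hL))\leq C$. By a union bound,
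\[
D_{S_{k,m}}\leq hL\big(\sqrt M+4\ln(2+k+|m|)\big)\qquad\text{for all }k,m,
\]
outside an event of probability at most $Ce^{-\sqrt M}$.

Let $\varphi\in\cT_2(\xi,\ell)$ with $2^{k-1}h<\ell\leq2^kh$. Its support lies in some $S=S_{k,m}$ with $|m|\lesssim1+|\xi|/h$. By Fubini's theorem,
\[
|\la\tilde\nu_0,\varphi\ra|=\Big|\int_S\partial_1\partial_2\varphi(x)\;\tilde\nu_0(S[x])\,dx\Big|\lesssim D_S .
\]
As $2+k+|m|\lesssim1+(|\xi|+\ell)/h$, the lemma follows.
\end{proof}

Take $\delta_*=Mh$. By \eqref{eq:w3},
\[
\rho_0(\xi,\ell)\geq M^{1-\eps^2}h\,\Big(1+\frac{|\xi|+\ell}h\Big)^{\eps^2}.
\]
Hence there is $M_0$, depending only on $\omega_0$, $T$ and $\eps$, such that
\begin{equation}\label{eq:good}
\text{\eqref{eq:hyp} holds on }\Omega_M\qquad\text{if }M\geq M_0\text{ and }(Mh)^{1-\eps}\ln N\leq c_1 .
\end{equation}
We apply this with $M=N^\eps$. For large $N$, Corollary~\ref{cor:traj} bounds all the errors by
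\[
CN^{(\eps-1/2)(1-\eps)}\ln N\leq N^{2\eps-1/2},
\]
outside an event of probability at most $C\exp(-N^{\eps/2})$. As $\eps$ can be taken arbitrarily small, Theorem~\ref{thm:all} is proved. \qed

\section{Proof of Theorem~\ref{thm:clt}}\label{sec:clt}

We take $\eps=1/20$, a fixed $M\geq M_0$ and $\delta_*=Mh$, and we assume that $N$ is large. In Steps 1 and 2 we work on $\Omega_M$, and the constants may depend on $M$. By \eqref{eq:good}, all the results of Section~\ref{sec:det} apply. Setting $e(t)=y(t)-X(t,x_0)$, we know from Corollary~\ref{cor:traj} that $|e|\lesssim h^{1-\eps}$. The same corollary and \eqref{eq:y} give
\begin{equation}\label{eq:e}
z_1(t)-X(t,x_0)=e(t)+O(h),\qquad\dot e=\nabla u\big(t,X(t,x_0)\big)e+v(t)+O(h).
\end{equation}
We shall express $v(t)$, up to $O(h)$, as a linear functional of $\nu_0$. With $r=h^{1/10}$, we decompose
\begin{equation}\label{eq:split}
v(t)=\int_{\delta_0(t)}^r\la\tilde\nu_t,K_\ell(-\,\cdot)\ra\,\frac{d\ell}\ell+\la\nu_t,K_{>r}(y(t)-\cdot)\ra .
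\end{equation}

\medskip

\textbf{Step 1: small scales.}
Let $\delta_0(t)\leq\ell\leq r$ and $\varphi=K_\ell(-\,\cdot)$. For $s\leq t$ we have $\varphi\circ\Xi_{s,t}\in C\ell^{-1}\cT_5(0,C\ell)$, and $(0,C\ell)$ is admissible at time $s$. Moreover $\delta_T(\ell)\lesssim h(\ell/h)^\eps$. By \eqref{eq:weak2}, \eqref{eq:quad} and \eqref{eq:lin},
\begin{equation}\label{eq:s1}
|\la\tilde\nu_t,\varphi\ra-\la\tilde\nu_0,\varphi\circ\Xi_{0,t}\ra|\lesssim h\Big(\frac h\ell\Big)^{1-2\eps}+\ell\,h^{1-\eps}.
\end{equation}

The flow $\Xi_{0,t}$ depends on all the vortices. We replace it by the linear map $F_t$ of \eqref{eq:F}, which depends only on $x_0$. The matrices $\nabla\Xi_{0,t}(0)$ and $F_t$ solve linear equations with coefficients $\nabla u(t,y(t))$ and $\nabla u(t,X(t,x_0))$, so they differ by $O(h^{1-\eps})$. On $B(0,C\ell)$ we therefore have
\[
|\nabla^i(\Xi_{0,t}-F_t)|\lesssim(\ell+h^{1-\eps})\,\ell^{1-i}\qquad\text{for }i=0,1,2 .
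\]
It follows that $\varphi\circ\Xi_{0,t}-\varphi\circ F_t$ belongs to $C(\ell+h^{1-\eps})\ell^{-1}\cT_2(0,C\ell)$, and \eqref{eq:hyp} gives
\begin{equation}\label{eq:s2}
|\la\tilde\nu_0,\varphi\circ\Xi_{0,t}-\varphi\circ F_t\ra|\lesssim(\ell+h^{1-\eps})\,h^{1-\eps}.
\end{equation}
The integrals of \eqref{eq:s1} and \eqref{eq:s2} over $[\delta_0(t),r]$, with respect to $d\ell/\ell$, are $O(h)$. For $h\leq\ell\leq\delta_0(t)$, Lemma~\ref{lem:init} gives $|\la\tilde\nu_0,\varphi\circ F_t\ra|\lesssim h$. The first term of \eqref{eq:split} is thus equal to
\begin{equation}\label{eq:small}
\big\la\nu_0,(K_{>h}-K_{>r})\big(F_t(x_0-\cdot)\big)\big\ra+O(h).
\end{equation}

\medskip

\textbf{Step 2: large scales.}
By Lemma~\ref{lem:vel}, the gradient of $K_{>r}*\nu_t$ is $O(h^{1-\eps}/r)$ on $B(y(t),1)$. Replacing $y(t)$ by $X(t,x_0)$ in the last term of \eqref{eq:split} therefore costs $O(h^{2-2\eps}/r)=O(h)$.

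For fixed $t$, we solve backwards the adjoint of the linearized Euler equation:
\[
\partial_sg_s+u\cdot\nabla g_s+K\star(g_s\nabla\omega_s)=0\quad\text{on }[0,t],\qquad g_t=K_{>r}(X(t,x_0)-\cdot).
\]
Equivalently, writing $X_s=X(s,\cdot)$,
\begin{equation}\label{eq:duh}
g_s\circ X_s=g_t\circ X_t+\int_s^t\big(K\star(g_\tau\nabla\omega_\tau)\big)\circ X_\tau\,d\tau .
\end{equation}
The operators $g\mapsto K\star(g\nabla\omega_\tau)$ are uniformly bounded on each space $C^i_b(\RR)$. So \eqref{eq:duh} has a unique solution, which depends on the initial positions only through $x_0$, and which satisfies $\|g_s\|_{L^\infty}\lesssim r^{-1}$ and $\|g_s\|_{C^5}\lesssim r^{-6}$.

As $K$ is odd, the second term on the right of \eqref{eq:weak} equals $\la\nu_s,K\star(g_s\nabla\omega_s)\ra$. Only the quadratic term remains, and the last claim of Lemma~\ref{lem:flux} yields
\begin{equation}\label{eq:large}
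|\la\nu_t,g_t\ra-\la\nu_0,g_0\ra|\lesssim h^{2-2\eps}r^{-6}=h^{13/10}.
\end{equation}

Let us extract the main part of $g_0$. Put $\Sigma_s=\supp\omega_s=X_s(\Sigma_0)$. Since $K\in L^{6/5}_{\rm loc}$, Young's inequality gives
\[
\|K\star(g\nabla\omega_s)\|_{L^2(\Sigma_s)}\lesssim\|g\|_{L^{3/2}(\Sigma_s)}.
\]
We have $\|g_t\|_{L^{3/2}(\Sigma_t)}\lesssim1$, and the flow preserves Lebesgue measure. Gronwall's lemma applied to \eqref{eq:duh} shows that $\|g_s\|_{L^{3/2}(\Sigma_s)}\lesssim1$, and then that $\|g_0-g_t\circ X_t\|_{L^2(\Sigma_0)}\lesssim1$.

Next, the vectors $X_t(x_0)-X_t(x)$ and $F_t(x_0-x)$ both have length comparable to $|x-x_0|$, and they differ by $O(|x-x_0|^2)$. As $|\nabla^iK_{>r}(\xi)|\lesssim|\xi|^{-1-i}$ for $i=0,1$, the values of $K_{>r}$ at these two points differ by $O(1)$. We conclude that
\begin{equation}\label{eq:g0}
g_0=K_{>r}\big(F_t(x_0-\cdot)\big)+\beta_t,\qquad\|\beta_t\|_{L^2(\omega_0)}\leq C,\qquad\|\beta_t\|_{L^\infty}\leq C/r,
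\end{equation}
where $\beta_t$ depends only on $t$, $N$ and $x_0$, and $C$ does not depend on $M$.

\medskip

\textbf{Step 3: reduction to a sum of independent variables.}
We define
\[
V_N(t)=\sqrt{\frac N{\ln N}}\;\big\la\nu_0,K_{>h}\big(F_t(x_0-\cdot)\big)\big\ra,
\]
and we let $Y_N$ solve \eqref{eq:Y} with $V_N$ in place of $V$. Gathering \eqref{eq:split}, \eqref{eq:small}, \eqref{eq:large} and \eqref{eq:g0}, we find that on $\Omega_M$, uniformly in $t$,
\[
v(t)=h\sqrt{\ln N}\;V_N(t)+\la\nu_0,\beta_t\ra+O(h).
\]
By \eqref{eq:e} and Gronwall's lemma, we get on $\Omega_M$
\[
\sup_{t\leq T}\big|z_1(t)-X(t,x_0)-h\sqrt{\ln N}\,Y_N(t)\big|\leq C_Mh+C\int_0^T|\la\nu_0,\beta_t\ra|\,dt .
\]
Given $x_0$, the positions $z_2(0),\dots,z_N(0)$ are independent with law $\omega_0$. Hence \eqref{eq:g0} gives $\E|\la\nu_0,\beta_t\ra|\leq Ch+C/(Nr)\leq Ch$. We let $N\to\infty$ and then $M\to\infty$, and obtain
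\begin{equation}\label{eq:linear}
\sup_{t\leq T}\Big|\sqrt{\frac N{\ln N}}\big(z_1(t)-X(t,x_0)\big)-Y_N(t)\Big|\longrightarrow0\quad\text{in probability.}
\end{equation}

\medskip

\textbf{Step 4: passing to the limit.}
We condition on $x_0$. Up to a deterministic term which tends to $0$ uniformly, $V_N(t)$ is a sum of $N-1$ independent centered variables, each bounded by $C/\sqrt{\ln N}$. Lindeberg's condition is thus satisfied.

The function $K_{>h}(F_t\xi)$ is $O((h+|\xi|)^{-1})$, and it equals $K(F_t\xi)$ for $|\xi|\geq Ch$. Using polar coordinates, the smoothness of $\omega_0$ and $\ln(1/h)=\frac12\ln N$, we see that the covariance of $V_N(t)$ and $V_N(s)$ converges to
\[
\frac{\omega_0(x_0)}2\int_0^{2\pi}K(F_te^{i\theta})\otimes K(F_se^{i\theta})\,d\theta .
\]
In complex notation $K(z)=i/(2\pi\bar z)$, so that
\[
K(F_te^{i\theta})=\frac i{2\pi\bar p_t}\sum_{k\geq0}\Big(-\frac{\bar q_t}{\bar p_t}\Big)^ke^{i(2k+1)\theta}.
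\]
Integrating term by term, we find the covariance \eqref{eq:cov}, which is that of \eqref{eq:V}. The finite-dimensional distributions of $V_N$ therefore converge to those of $V$.

We also have $|\partial_tK_{>h}(F_t\xi)|\lesssim(h+|\xi|)^{-1}$. The same variance computation then shows that $\E\|V_N\|^2_{H^1(0,T)}$ is bounded, so the laws of $V_N$ are tight in $C([0,T],\RR)$. Hence, for each fixed $x_0$, the process $V_N$ converges in law to $V$, and $Y_N$ converges in law to $Y$. We integrate with respect to $x_0$ by dominated convergence, and \eqref{eq:linear} completes the proof. \qed

\section{Some further properties}\label{sec:add}

We keep the assumptions of Theorem~\ref{thm:all}. We first record that the normalization in Theorem~\ref{thm:clt} gives the exact size of the error.

\begin{corollary}
For every $\lambda>0$ there exists $A>1$ such that, for $N$ large,
\[
\mathbb P\Big(\frac1A\sqrt{\frac{\ln N}N}\leq\sup_{t\leq T}|z_1(t)-X(t,z_1(0))|\leq A\sqrt{\frac{\ln N}N}\,\Big)\geq1-\lambda .
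\]
\end{corollary}

\begin{proof}
Almost surely $\omega_0(x_0)>0$ and $\zeta_0\neq0$, so that $\dot Y(0)=V(0)\neq0$. Thus $0<\sup_{t\leq T}|Y(t)|<\infty$ almost surely, and we apply Theorem~\ref{thm:clt}.
\end{proof}

For smooth kernels, the errors of different particles are driven by the same fluctuation field and are in general correlated. Here the main contribution comes from the neighborhood of each vortex, and the correlations vanish in the limit.

\begin{proposition}
For fixed $n$, the pairs of Theorem~\ref{thm:clt} associated with $z_1,\dots,z_n$ converge jointly in law to $n$ independent copies of $(x_0,Y)$.
\end{proposition}

\begin{proof}
By symmetry, \eqref{eq:linear} holds for each of these vortices. We condition on $z_1(0),\dots,z_n(0)$, which are almost surely distinct. Their own contributions to the $n$ processes $V_N$ then tend to $0$ uniformly, and Step 4 applies to the vector formed by these processes. For $j\neq k$, the covariance between the $j$-th and the $k$-th process is bounded by
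\[
\frac C{\ln N}\Big(1+\int_{\RR}\frac{\omega_0(x)\,dx}{|x-z_j(0)|\,|x-z_k(0)|}\Big),
\]
which tends to $0$. The limits are jointly Gaussian, hence conditionally independent. The result follows because the initial positions are independent.
\end{proof}

\end{document}
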